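\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bB}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bu}{\mathbf u}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Efimov's geometric law for three bosons]
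{Efimov's geometric law and the number of bound states of three bosons on $\Z^3$ and $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study three identical bosons on $\Z^3$ or $\R^3$. The pair potential may change sign, decays faster than $|x|^{-2}$ by some power, and produces a zero energy resonance but no bound pair at rest.

We prove that the negative eigenvalues at zero total quasi-momentum satisfy
\[
z_n=-\kappa_*^2\,e^{-2\pi n/\lambda_0}\bigl(1+O(e^{-\gamma n})\bigr),
\]
where $\lambda_0\approx1.00624$ is Efimov's constant and $\kappa_*,\gamma>0$.

This follows from an integer-part formula for the counting function, which is uniform up to the bottom of the essential spectrum and allows the total quasi-momentum $K$ and the coupling constant to vary. In particular, as $K\to0$ the lattice operator $H(K)$ has $\frac{\lambda_0}{\pi}|\log|K||+O(1)$ negative eigenvalues and $\frac{2\lambda_0}{\pi}|\log|K||+O(1)$ eigenvalues below its essential spectrum.
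\end{abstract}
\maketitle

\section{Introduction}

Let $H(K)$ be the energy operator of three identical bosons on $\Z^3$ with total quasi-momentum $K$, and let $N(K,z)$ be the number of its eigenvalues below $z$. If the two-particle operator is nonnegative and has a zero energy resonance, then $H(0)$ has infinitely many negative eigenvalues $z_1\le z_2\le\dots$. This is Efimov's effect \cite{Efi}. It was proved on $\R^3$ by Yafaev \cite{Yaf}, and on the lattice, for on-site interactions, by Lakaev \cite{L93}. The aim of this paper is to locate the individual eigenvalues.

Sobolev \cite{Sob} and Tamura \cite{Tam} found the leading term of the counting function on $\R^3$. For on-site interactions on $\Z^3$ see \cite{AL,ALM}. Albeverio, Lakaev and Xalxo'jaev \cite{ALX} treated attractive lattice potentials of order $o(|x|^{-3-\theta})$, $\theta>1/2$, and obtained
\begin{equation}\label{old}
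\lim_{z\to-0}\frac{N(0,z)}{|\log|z||}=\frac{\lambda_0}{2\pi},\qquad
\lim_{K\to0}\frac{N(K,0)}{|\log|K||}=\frac{\lambda_0}{\pi}.
\end{equation}
Here $\lambda_0$ is the positive zero of
\begin{equation}\label{T0}
T_0(\lambda)=1-\frac{8\sinh(\pi\lambda/6)}{\sqrt3\,\lambda\cosh(\pi\lambda/2)}.
\end{equation}

The first limit says that $|z_n|=\exp(-2\pi n/\lambda_0+o(n))$. The recent results of \cite{L26}, for a fermionic lattice system, have the same precision. Efimov predicted more, namely the \emph{geometric law} $z_{n+1}/z_n\to e^{-2\pi/\lambda_0}$ and, near the resonance, a \emph{radial law} describing all shallow levels by one constant and one universal function (see \cite[Section 6.2]{BH}). The geometric law is known for solvable zero-range models: the Minlos--Faddeev Hamiltonian \cite{MF} (see also \cite{AHW}), its version with a three-body hard core \cite{FFT}, and a Born--Oppenheimer model \cite{BFT}. As pointed out in \cite{FFT,BFT}, the works on ordinary pair potentials do not give it.

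Our results hold for potentials of any sign that are $O(|x|^{-2-\theta})$ for some $\theta>0$. They are the following.

(i) The geometric law holds on $\Z^3$ and on $\R^3$, with an exponentially small relative error. The coupling constants at which the successive bound states appear also converge geometrically (Theorem \ref{geom}).

(ii) Both formulas \eqref{old} hold with bounded remainders. The number of all eigenvalues of $H(K)$ below the essential spectrum is $2N(K,0)+O(1)$ (Theorem \ref{thK}).

(iii) These statements follow from a form of the radial law (Theorem \ref{main}). It gives the counting function exactly, outside narrow transition regions, up to at most $\dim\Ker H(0)$ extra eigenvalues. Extra eigenvalues never occur in (i), and $\Ker H(0)=0$ for generic resonant potentials (Theorem \ref{generic}).

As in \cite{Sob,ALX}, we reduce the problem to a convolution operator on a long interval. The compact perturbations discarded there shift the eigenvalues, so we keep them and show that each end of the interval contributes a phase. The resulting rule resembles the one for eigenvalues of Toeplitz matrices \cite{DIK}, and we prove it by the gluing method familiar from problems with cylindrical ends. The main difficulty is that an end may have a decaying null vector. At the small-momentum end we exclude this. At the other end we show that such vectors come from square integrable zero modes of $H(0)$, which have no effect on (i).

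The paper is arranged as follows. Section 2 introduces the operators and Section 3 the resonance condition. The results are stated in Section 4. Section 5 treats the two-particle operators, and Section 6 the Birman--Schwinger reduction. Section 7 studies the model operators, and Section 8 the zero modes. The proofs are completed in Section 9.

We use the following notation. The space $X$ is $\Z^3$ or $\R^3$, and $X^*$ is $\T^3=(-\pi,\pi]^3$ or $\R^3$, respectively. Integrals over $\Z^3$ are sums, $\hat F(k)=\int_Xe^{-ik\cdot x}F(x)\,dx$, and functions of $k$ act as Fourier multipliers. We put $\la x\ra=(1+x^2)^{1/2}$ and $L^2_a=\la x\ra^{-a}L^2(X)$. The dimension of the negative spectral subspace of $A$ is $n_-(A)$, and \emph{positive definite} means $A\ge c>0$. All operators are real, and we work in real Hilbert spaces; for complex parameters $\la\cdot,\cdot\ra$ is extended bilinearly. The exponent $\gamma>0$ is small and will be decreased finitely many times.

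\section{The energy operators and their fibers}

Let $\varepsilon(k)=\sum_j(1-\cos k_j)$ if $X=\Z^3$, and $\varepsilon(k)=k^2/2$ if $X=\R^3$. Write $\omega=2\varepsilon=\omega_1+\omega_2+\omega_3$, where $\omega_j=2(1-\cos k_j)$ or $k_j^2$. Let $v$ be a bounded, real, even function on $X$, and let $\mu>0$ be a coupling constant. We omit the index $\mu$ when $\mu=1$.

The two-particle operator with total quasi-momentum $k$ is
\[
h_\mu(k)=\varepsilon(k/2+\cdot)+\varepsilon(k/2-\cdot)-\mu v .
\]
It acts in the space $\fh$ of even functions in $L^2(X)$. Thus $h(0)=\omega-v$.

The three-particle Hamiltonian is $\sum_i\varepsilon(k^{(i)})-\mu V$, where $V=\sum_{i<j}v(x_i-x_j)$. On the fiber of total quasi-momentum $K$ we write the three momenta as $K/3+p$, $K/3+q$, $K/3-p-q$. The fiber operator acts on the functions $\Psi\in L^2(X^*\times X^*)$ that are symmetric in $p,q,-p-q$, and equals
\begin{gather*}
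H_\mu(K)=E_{\min}(K)+E_K-\mu V,\qquad E_{\min}(K)=3\varepsilon(K/3),\\
E_K(p,q)=\varepsilon(K/3+p)+\varepsilon(K/3+q)+\varepsilon(K/3-p-q)-E_{\min}(K).
\end{gather*}
On $\R^3$ the function $E_K$ does not depend on $K$, and there we always take $K=0$. Put $Q(p,q)=p^2+p\cdot q+q^2$. By Taylor's formula, for small $K$,
\begin{equation}\label{E}
\begin{gathered}
E_K=E_0\,(1+O(|K|)),\qquad E_0\asymp p^2+q^2,\qquad E_0=Q+O(Q^2),\\
E_0(p,k-p/2)\ge c\,(p^2+\omega(k)).
\end{gathered}
\end{equation}

By the HVZ theorem (cf.\ \cite[Theorem 5.2]{ALX}), the essential spectrum of $H_\mu(K)$ begins at
\[
\tau_\mu(K)=\inf_k\{\inf\sigma(h_\mu(k))+\varepsilon(K-k)\}\le E_{\min}(K).
\]
In the proofs this formula serves as the definition of $\tau_\mu(K)$. We set $N_\mu(K,z)=n_-(H_\mu(K)-z)$.

\section{The zero energy resonance}

We shall often use Hardy's inequality in the form
\begin{equation}\label{hardy}
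\la x\ra^{-a}\omega^{-a/2}\ \text{ is bounded in }L^2(X)\text{ for }0\le a<3/2 .
\end{equation}
The following is assumed throughout.

\begin{hypothesis}\label{hyp}
For some $\nu\in(0,1/4)$ one has $|v(x)|\le C\la x\ra^{-2-2\nu}$, and the largest eigenvalue of the compact operator $\omega^{-1/2}v\,\omega^{-1/2}$ in $L^2(X)$ is $1$.
\end{hypothesis}

The second condition says that $\omega-v\ge0$ and that $(\omega-v)\phi=0$ has a nonzero solution $\phi\in\omega^{-1/2}L^2$. The next lemma shows that $\phi$ is a resonance in the sense of \cite{ALX}. Nonnegativity of $h(0)$ is used in \cite{ALX} as well, since it is equivalent to $\tau(0)=0$.

Let $Y$ be the space of even functions in $L^2_{3/2+\nu}$. By Sobolev's embedding, $\hat F$ is bounded and $\nu$-H\"older continuous for $F\in Y$. By \eqref{hardy}, for every multiplier $r$ with $|r|\le C/\omega$,
\begin{equation}\label{gain}
vr:L^2_a\to L^2_{a+2\nu}\ \text{ is bounded for }1/2<a<3/2 .
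\end{equation}

\begin{lemma}\label{res}
The solution $\phi$ is unique up to a factor, is even, and is not in $L^2$. Moreover $F_0=v\phi\in Y$, and $\varphi=\hat F_0$ satisfies $\varphi(0)\ne0$.
\end{lemma}

\begin{proof}
The solutions are the minimizers of the form of $\omega-v$. So if $\phi$ is a solution, so are $|\phi|$ and $\phi_\pm$. A nonnegative solution with a zero vanishes identically, by Harnack's inequality on $\R^3$ and directly by the equation on $\Z^3$. Hence a nonzero solution has no zeros. This gives uniqueness and evenness, and we may take $\phi>0$. By \eqref{hardy}, $F_0\in L^2_{1+\nu}$. Iterating $F_0=v\omega^{-1}F_0$ with \eqref{gain} gives $F_0\in Y$.

Let $w$ be smooth and equal to $|x|^{-1}+|x|^{-1-\nu}$ for $|x|\ge1$. Then $(\omega-v)w\le0$ outside some ball. Choose $c>0$ with $cw<\phi$ on that ball. The form of $\omega-v$ is nonpositive on $(cw-\phi)_+$. This function is therefore a solution with zeros, so it vanishes. Thus $\phi\ge cw$, and $\phi$ is in neither $L^2$ nor $L^3$. If $\varphi(0)=0$, then $\hat\phi=\varphi/\omega\in L^{3/2}$, and the Hausdorff--Young inequality gives $\phi\in L^3$, a contradiction.
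\end{proof}

We normalize $\phi$ by $\varphi(0)=\sqrt{4\pi}$ and put
\[
a_j=\la\phi,\omega_j\phi\ra>0,\qquad\text{so that}\qquad a_1+a_2+a_3=\la\phi,v\phi\ra .
\]

\section{Statement of the main results}

Call $(K,\mu)$ \emph{admissible} if it is close enough to $(0,1)$ and either $K=0$ or $\mu\ge1$. Set
\[
\alpha=\sum_{j=1}^3a_j\Bigl(\mu-1+\frac{K_j^2}{18}\Bigr).
\]
For admissible pairs $|\alpha|\asymp|\mu-1|+K^2$. This number plays the role of the inverse scattering length.

\begin{theorem}\label{thr}
Let $(K,\mu)$ be admissible. If $\alpha\le0$, then $\tau_\mu(K)=0$. If $\alpha>0$, then $(E_{\min}(K)-\tau_\mu(K))^{1/2}=\alpha+O(\alpha^{1+\nu})$.
\end{theorem}

Let $\beta=(E_{\min}(K)-\tau_\mu(K))^{1/2}$ if $\alpha>0$, and $\beta=\alpha$ otherwise. For $z\le\tau_\mu(K)$ define $\kappa$, $R$ and $\vartheta\in[-\pi/2,\pi/4]$ by
\[
\kappa=(E_{\min}(K)-z)^{1/2},\qquad(\kappa,\beta)=R\,(\cos\vartheta,\sin\vartheta).
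\]

\begin{theorem}\label{main}
There is a continuous function $\Theta$ on $[-\pi/2,\pi/4]$, independent of $v$ and $X$, with $\Theta(\vartheta)=O(\vartheta)$ as $\vartheta\to0$, for which the following holds. Under Hypothesis \ref{hyp} the number $n_0=\dim\Ker H(0)$ is finite, and there are $\kappa_*,\gamma,C,R_0>0$ such that
\begin{equation}\label{law}
\lfloor\Phi-CR^\gamma\rfloor\le N_\mu(K,z)\le\lfloor\Phi+CR^\gamma\rfloor+n_0,
\qquad
\Phi=\frac{\lambda_0}{\pi}\log\frac{\kappa_*}{R}+\frac{\Theta(\vartheta)}{\pi},
\end{equation}
for all admissible $(K,\mu)$ and all $z\le\tau_\mu(K)$ with $0<R<R_0$. If $K=0$ and $\mu\le1$, then \eqref{law} holds without the term $n_0$.
\end{theorem}

\begin{theorem}\label{geom}
Let $z_1\le z_2\le\dots$ be the negative eigenvalues of $H(0)$, repeated according to multiplicity, and let $\mu_n=\inf\{\mu>0:N_\mu(0,0)\ge n\}$. Then
\begin{align*}
z_n&=-\kappa_*^2\,e^{-2\pi n/\lambda_0}\bigl(1+O(e^{-\gamma n})\bigr),\\
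1-\mu_n&=\frac{\kappa_*e^{\Theta(-\pi/2)/\lambda_0}}{\la\phi,v\phi\ra}\,e^{-\pi n/\lambda_0}\bigl(1+O(e^{-\gamma n})\bigr).
\end{align*}
In particular, all but finitely many $z_n$ are simple, $z_{n+1}/z_n\to e^{-2\pi/\lambda_0}$, and $N(0,z)=\frac{\lambda_0}{2\pi}|\log|z||+O(1)$ as $z\to-0$.
\end{theorem}

\begin{theorem}\label{thK}
Let $X=\Z^3$. For small $K\ne0$ there are $l,l'\in\{0,\dots,n_0\}$ such that
\begin{align*}
N(K,0)&=\Bigl\lfloor\frac{\lambda_0}{\pi}\log\frac{\sqrt6\,\kappa_*}{|K|}+O(|K|^\gamma)\Bigr\rfloor+l,\\
N(K,\tau(K))&=\Bigl\lfloor\frac{\lambda_0}{\pi}\log\frac{9\sqrt2\,\kappa_*}{\sum_ja_jK_j^2}+\frac{\Theta(\pi/4)}{\pi}+O(|K|^\gamma)\Bigr\rfloor+l'.
\end{align*}
\end{theorem}

For fixed $\nu$, the potentials satisfying Hypothesis \ref{hyp} form a complete metric space $\mathcal R$ with respect to the norm $\|\la x\ra^{2+2\nu}v\|_\infty$.

\begin{theorem}\label{generic}
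The potentials with $n_0=0$ form a dense $G_\delta$ subset of $\mathcal R$.
\end{theorem}

\begin{remark}
We do not optimize $\gamma$, and we do not decide whether $n_0>0$ can occur. Nothing is claimed when both $K\ne0$ and $\mu<1$, since then the terms of $\alpha$ can cancel.
\end{remark}

\section{Spectral properties of the two-particle operators}

Since $v$ may change sign, we use Schur complements. Let $b$ be self-adjoint on an orthogonal sum of two spaces labelled $+$ and $-$, with $-b_{--}$ positive definite. Put $b^\sharp=b_{++}-b_{+-}b_{--}^{-1}b_{-+}$. Then
\begin{equation}\label{max}
\la f_+,b^\sharp f_+\ra=\max_{f_-}\la f_++f_-,b(f_++f_-)\ra .
\end{equation}
Hence $n_-(b^\sharp)$ and the positive definiteness of $b^\sharp$ are preserved under $b\mapsto\Lambda^*b\Lambda$, for every isomorphism $\Lambda$ that is the identity on the minus space.

\begin{lemma}\label{BS}
Let $T$ be positive definite, $U=(U_+,U_-)$ bounded, $J=1\oplus(-1)$, and $b=\mu^{-1}J-UT^{-1}U^*$. Then
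\[
b^\sharp=\mu^{-1}-U_+(T+\mu U_-^*U_-)^{-1}U_+^*,\qquad n_-(T-\mu U^*JU)=n_-(b^\sharp).
\]
Moreover, $T-\mu U^*JU$ is positive definite if and only if $b^\sharp$ is.
\end{lemma}

\begin{proof}
The first formula is the resolvent identity. The rest is the usual Birman--Schwinger principle with unperturbed operator $T+\mu U_-^*U_-$.
\end{proof}

Let $u=|v|^{1/2}$. Let $J=1$ where $v\ge0$ and $J=-1$ elsewhere, and let $\fh_\pm$ be the eigenspaces of $J$. For admissible $(K,\mu)$ and small $\kappa\ge0$ put
\[
r_p(k)=(E_K(p,k-p/2)+\kappa^2)^{-1},\qquad b(p)=\mu^{-1}J-u\,r_p\,u .
\]
Lemma \ref{BS} relates $b(p)$ to $h_\mu(2K/3-p)+\varepsilon(K/3+p)-z$, where $z=E_{\min}(K)-\kappa^2$. A superscript $\circ$ denotes the value at the \emph{critical point} $(K,\mu,\kappa)=(0,1,0)$. By \eqref{E},
\begin{equation}\label{dres}
|(E_K+\kappa^2)^{-1}-E_0^{-1}|\le C|K|E_0^{-1}+C\kappa^{2\nu}E_0^{-1-\nu}.
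\end{equation}
Together with \eqref{hardy} this gives
\begin{equation}\label{db}
\sup_p\|b(p)-b^\circ(p)\|\le C(\kappa+|\alpha|)^{2\nu}.
\end{equation}
By Lemma \ref{res}, the kernel of $b_0=b^\circ(0)=J-u\omega^{-1}u$ is spanned by $\psi=Ju\phi$. Note that $u\psi=F_0$.

\begin{lemma}\label{two}
Let $p$ be real and small, or complex with $|p|\le\kappa/2$. Put $t=|p|+\kappa+|\alpha|$. Then
\begin{gather*}
\|b(p)-b_0\|\le Ct^{2\nu},\qquad\|b(p)\psi\|\le Ct^{1/2+\nu},\\
\la\psi,b(p)\psi\ra=(\tfrac34p^2+\kappa^2)^{1/2}-\alpha+O(t^{1+\nu}).
\end{gather*}
Moreover, for real $p$ and $F\in Y$,
\begin{equation}\label{pair}
\la F_0,(\omega^{-1}-r_p^\circ)F\ra=\frac{\sqrt3}{2}|p|\frac{\hat F(0)}{\sqrt{4\pi}}+O(|p|^{1+\nu}\|F\|_Y).
\end{equation}
\end{lemma}

\begin{proof}
We have $1/r_p=\sum c_j\omega_j+\zeta^2$. Here $c_j=\cos(K_j/3-p_j/2)$ on $\Z^3$, $c_j=1$ on $\R^3$, and
\[
\zeta^2=E_K(p,-p/2)+\kappa^2=(\tfrac34p^2+\kappa^2)(1+O(|K|+|p|)).
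\]
We may take $|\arg\zeta|\le\pi/4$. Thus $|r_p|\le C(\omega+|\zeta|^2)^{-1}$, and
\[
\frac1\omega-r_p=I_1+I_2,\qquad I_1=\frac{\zeta^2}{\omega(\omega+\zeta^2)},\qquad
I_2=\frac{r_p\sum(c_j-1)\omega_j}{\omega+\zeta^2}.
\]
Since $|I_1|\le Ct^{2\nu}\omega^{-1-\nu}$ and $|I_2|\le Ct/\omega$, the first bound follows from \eqref{hardy}. For the second, use in addition $b_0\psi=0$ and $\|\omega^{(1+\nu)/2}I_1\varphi\|_2\le Ct^{1/2+\nu}$.

H\"older continuity of $\varphi\hat F$ gives
\[
(2\pi)^{-3}\int I_1\varphi\hat F\,dk=\frac{\varphi(0)\hat F(0)}{4\pi}\,\zeta+O(|\zeta|^{1+\nu}\|F\|_Y).
\]
This proves \eqref{pair}, because $c_j^\circ=1+O(p^2)$. Next, $I_2$ differs from $\sum(c_j-1)\omega_j/\omega^2$ by $O(t^2/\omega+t|I_1|)$. Therefore $\la F_0,I_2F_0\ra=\sum(c_j-1)a_j+O(t^2)$. It remains to note that $1-c_j=K_j^2/18+O(t^{3/2})$ and $\la\psi,J\psi\ra=\sum a_j$.
\end{proof}

The operator $b_0^\sharp$ is nonnegative, by Lemma \ref{BS} and \eqref{db}. It is a compact perturbation of the identity, and its kernel is spanned by the component $\psi_+\ne0$ of $\psi$. Let $P_1$ be the orthogonal projection onto $\fh_1=\{\psi_+\}^\perp\supset\fh_-$. Then $(P_1b_0P_1)^\sharp$ is positive definite on $\fh_1\ominus\fh_-$.

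Fix a small $\delta>0$ and let $\bB=\{|p|\le\delta\}$. Put $b_1(p)=P_1b(p)P_1$ on $\fh_1$ for $p\in\bB$, and $b_1(p)=b(p)$ on $\fh$ otherwise. Near the critical point,
\begin{equation}\label{pos}
b_1(p)^\sharp\ge c>0\qquad\text{for all }p\in X^*.
\end{equation}
For $p\in\bB$ this follows from Lemma \ref{two}. For the other $p$, note that $\la f,h(k)f\ra\ge\la|f|,h(0)|f|\ra\ge0$. Hence $1/r_p^\circ+v_-\ge v_++\varepsilon(p)\ge(1+c)v_+$, and we apply Lemma \ref{BS} and \eqref{db}.

In particular $b_1(p)$ is invertible. For $p\in\bB$ define
\[
\psi_p=\psi-b_1(p)^{-1}P_1b(p)\psi,\qquad d(p)=\la\psi_p,b(p)\psi_p\ra .
\]
In the decomposition $\fh=\R\psi_p\dotplus\fh_1$ the form of $b(p)$ is $d(p)\oplus b_1(p)$. By Lemma \ref{two},
\begin{equation}\label{d}
\|\psi_p-\psi\|\le Ct^{1/2+\nu},\qquad d(p)=(\tfrac34p^2+\kappa^2)^{1/2}-\alpha+O(t^{1+\nu}).
\end{equation}
The function $d$ is analytic in the complex ball $|p|<\kappa/2$, and \eqref{d} holds there too.

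\begin{proof}[Proof of Theorem \ref{thr}]
If $\alpha\le0$, then $K=0$, $\mu\le1$ and $h_\mu(k)\ge0$, so $\tau_\mu(0)=0$. Let $\alpha>0$. For small $\kappa>0$, Lemma \ref{BS} and \eqref{pos} show that $z<\tau_\mu(K)$ if and only if $d>0$ on $\bB$. For large $C$, by \eqref{d}, this holds when $\kappa=\alpha+C\alpha^{1+\nu}$, and it fails at $p=0$ when $\kappa=\alpha-C\alpha^{1+\nu}$.
\end{proof}

From now on, either $z<\tau_\mu(K)$ and $R$ is small, or we are at the critical point. In both cases $|K|\le C\kappa^{1/2}$ and $t\asymp|p|+R$. Put
\[
d_0(p)=(\tfrac34p^2+\kappa^2)^{1/2}-\beta,\qquad\rho(p)=\min(|p|+\kappa,1).
\]
The next lemma gives uniformity up to the threshold, where $d$ acquires a zero.

\begin{lemma}\label{weight}
There is a point $p_*$ with $|p_*|\le\kappa/4$ such that, with $m(p)=1+\kappa/|p|+\kappa/|p-p_*|$, we have on $\bB$
\begin{gather*}
d^{-1/2}+d_0^{-1/2}\le Cm\rho^{-1/2},\qquad d^{-1/2}\|\psi_p-\psi\|\le Cm,\\
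|d^{-1/2}-d_0^{-1/2}|\le Cm^{5/4}\rho^{-1/2+\nu/8}.
\end{gather*}
If $\beta\le0$, these bounds hold with $m=1$.
\end{lemma}

\begin{proof}
By \eqref{d} and Theorem \ref{thr}, $|d-d_0|\le Ct^{1+\nu}$. If $\beta\le0$ or $|p|\ge\kappa/4$, then $d\asymp d_0\asymp t\ge\rho$, and the bounds hold with $m=1$.

Let $\beta>0$, so that $R\asymp\kappa$. On the real ball $|p|\le\kappa/4$ the Hessian of $d_0$ is at least $c/\kappa$. By Cauchy's estimates the Hessian of $d-d_0$ is $O(\kappa^{\nu-1})$ there. Let $p_*$ minimize $d$ on this ball. Since $d>0$, we get $d\ge c|p-p_*|^2/\kappa$. Also $d_0\ge cp^2/\kappa$. This gives the first two bounds. The difference in the third is at most $Cm\kappa^{-1/2}$, and also at most $Cm^3\kappa^{-1/2+\nu}$. Take the geometric mean with exponents $7/8$ and $1/8$.
\end{proof}

Splitting the integrals at $|p|=\kappa$, we see that, uniformly in the parameters,
\begin{equation}\label{int}
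\|m\rho^{-a}\|_{L^r+L^\infty}\le C\quad(r<3,\ a<3/r),\qquad
\|m^{5/4}\rho^{-a}\|_{L^2(\bB)}\le C\quad(a<3/2).
\end{equation}

\section{Birman--Schwinger principle for the operator $H_\mu(K)$}

Let $\cK=L^2(X^*;\fh)$, $\cK_\pm=L^2(X^*;\fh_\pm)$, and
\[
(U\Psi)(p,x)=\sqrt3\,(2\pi)^{-3/2}u(x)\int e^{i(q+p/2)\cdot x}\Psi(p,q)\,dq .
\]
On symmetric functions $V=U^*JU$. So Lemma \ref{BS} gives $N_\mu(K,z)=n_-(\cB^\sharp)$, where
\[
\cB=\mu^{-1}J-U(E_K+\kappa^2)^{-1}U^*=b-Z.
\]
Here $b$ acts as $b(p)$ in each fiber. The operator $Z$ comes from the two exchange terms of the symmetrization in $U^*$. With $F=uf$ and $F'=uf'$,
\begin{equation}\label{Z}
\la f,Zf'\ra=\frac{2}{(2\pi)^3}\iint\frac{\hat F(p,q+p/2)\,\hat F'(q,p+q/2)}{E_K(p,q)+\kappa^2}\,dp\,dq .
\end{equation}
By \eqref{hardy} and \eqref{dres}, $Z^\circ$ is bounded and $\|Z-Z^\circ\|\le CR^{2\nu}$. For $\kappa>0$, truncating $u$ and $(E_K+\kappa^2)^{-1}$ to bounded sets approximates $Z$ in norm by Hilbert--Schmidt operators. Hence $Z$ and $Z^\circ$ are compact.

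Let $\cK_1=\{\eta\in\cK:\eta(p)\in\fh_1\text{ for }p\in\bB\}$ and $\cG=\cK_1\ominus\cK_-$. Define
\[
\Lambda:L^2(\bB)\oplus\cK_1\to\cK,\qquad\Lambda(g,\eta)(p)=d(p)^{-1/2}g(p)\psi_p+\eta(p).
\]
For $z<\tau_\mu(K)$ this is an isomorphism. Therefore
\begin{equation}\label{count}
N_\mu(K,z)=n_-(\cA^\sharp),\qquad\cA=\Lambda^*\cB\Lambda=(1\oplus b_1)-\Lambda^*Z\Lambda,
\end{equation}
where the minus space is still $\cK_-$. At the critical point $\Lambda^\circ$ is unbounded, but $(\Lambda^\circ)^{-1}$ is bounded and is the norm limit of $\Lambda^{-1}$. We define $\cA^\circ$ first as a form, for $g$ vanishing near $0$.

Let $M$ be the operator in $L^2(\bB)$ with kernel
\begin{equation}\label{M}
M(p,q)=\frac{1}{\pi^2}\,\frac{d_0(p)^{-1/2}d_0(q)^{-1/2}}{Q(p,q)+\kappa^2}.
\end{equation}
Substitute $G(y,e)=|p|^{3/2}g(p)$, where $p=\delta\exp(-y)\,e$ and $e\in\mathbb S^2$. As in \cite{Sob,ALX}, this turns $M^\circ$ into the compression $S_+$ to $y>0$ of the convolution with $S(y)$, where $S(y)$ is the operator in $L^2(\mathbb S^2)$ with kernel
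\begin{equation}\label{S}
S(y;e,e')=\frac{1}{\sqrt3\,\pi^2}\,\frac{1}{\cosh y+e\cdot e'/2}.
\end{equation}
Since $\|S(y)\|\le Ce^{-|y|}$, the operator $M^\circ$ is bounded. Let $\varrho$ act as $\rho$ on $L^2(\bB)$ and as $1$ on $\cK_1$.

\begin{proposition}\label{red}
The form $\cA^\circ$ is bounded. There is a self-adjoint operator $B$ in $L^2(\bB)\oplus\cG$, independent of the parameters, such that $(\varrho^\circ)^{-\gamma}B(\varrho^\circ)^{-\gamma}$ is compact and, in operator norm,
\[
\cA^\sharp=(1-M)\oplus(b_1^\circ)^\sharp-B+O(R^\gamma).
\]
This includes the critical point, where $R=0$.
\end{proposition}

\begin{proof}
Put $W=\Lambda^*Z\Lambda-(M\oplus0)$. We first show that
\begin{equation}\label{W}
\|\varrho^{-\gamma}W\varrho^{-\gamma}\|\le C .
\end{equation}
Fix $r\in(2,3)$ with $u\in L^r$, and take $\gamma<\nu/16$ with $1+3\gamma<3/r$. By Lemma \ref{weight},
\[
\Lambda\varrho^{-\gamma}(g,\eta)=d^{-1/2}\rho^{-\gamma}g\,\psi+m\rho^{-\gamma}\tilde\eta,\qquad\|\tilde\eta\|_\cK\le C\|(g,\eta)\|.
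\]
We insert these two terms into \eqref{Z}.

Suppose that both vectors are of the first kind. By \eqref{E} and the bound $|K|\le C\kappa^{1/2}$,
\[
\frac{2}{(2\pi)^3}\frac{\varphi(q+p/2)\varphi(p+q/2)}{E_K+\kappa^2}=\frac{1+O((\rho(p)+\rho(q))^\nu)}{\pi^2(Q+\kappa^2)}.
\]
After subtracting $\rho^{-\gamma}M\rho^{-\gamma}$, Lemma \ref{weight} leaves a kernel bounded by $Cw(p)w(q)$, where $w=m^{5/4}\rho^{-3/2+\nu/16-\gamma}$. By \eqref{int} its Hilbert--Schmidt norm is bounded.

For the other terms, the H\"older and Hausdorff--Young inequalities give, uniformly in $k$ and for $f\in\fh$,
\begin{equation}\label{HY}
\|w\,\widehat{uf}(\cdot+k)\|_2\le C\|w\|_{L^r+L^\infty}\|f\|,\qquad
\|w\,\varphi(\cdot+k)\|_2\le C\|w\|_{L^2+L^\infty}.
\end{equation}
Also $(E_K+\kappa^2)^{-1}\le C\rho(p)^{-a}\rho(q)^{a-2}$ for $0\le a\le2$. So the product of the scalar weights in \eqref{Z} is at most $Cw_1(p)w_2(q)$, with the following choices. If both vectors are of the second kind, take $w_1=w_2=m\rho^{-1-\gamma}$. If only the vector depending on $p$ is of the first kind, take $w_1=m\rho^{-1-3\gamma}$ and $w_2=m\rho^{-3/2+\gamma}$. Apply the Cauchy--Schwarz inequality, attaching $w_2(q)$ to the first factor of the numerator and $w_1(p)$ to the second. Then \eqref{HY} and \eqref{int} prove \eqref{W}. In particular $\cA^\circ$ is bounded.

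For $\sigma\ge R$ let $\chi$ restrict the component $g$ to $|p|\ge\sigma$ and leave $\eta$ unchanged. By \eqref{W}, $\|W-\chi W\chi\|\le C\sigma^\gamma$, and the same holds for $W^\circ$. For $|p|\ge\sigma$ we have $d,d_0,d^\circ\ge c\sigma$. Moreover $Z,\psi_p,d,d_0$ differ from their critical values by $O(R^{2\nu})$. Hence $\|\chi(W-W^\circ)\chi\|\le C\sigma^{-4}R^{2\nu}$. Taking $\sigma=R^{\nu/4}$ and decreasing $\gamma$, we obtain
\[
\cA=(1-M)\oplus b_1^\circ-W^\circ+O(R^\gamma).
\]
Each $\chi W^\circ\chi$ is compact. Since \eqref{W} holds with a larger exponent than the present $\gamma$, the operator $(\varrho^\circ)^{-\gamma}W^\circ(\varrho^\circ)^{-\gamma}$ is compact.

Finally, $\cA_{--}=\cB_{--}\le-1/\mu$, and $M$ enters only the plus block. So we may take Schur complements, with $B=(0\oplus b_1^\circ)^\sharp-((0\oplus b_1^\circ)-W^\circ)^\sharp$. Every term of $B$ contains a factor $W^\circ$, and it acts on or into $L^2(\bB)$ only through such a factor. This gives the weighted compactness of $B$.
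\end{proof}

\section{The model operators}

\subsection{The symbol}
Split $L^2(\mathbb S^2)$ into the constants and their orthogonal complement. Then $S=s_0\oplus S_\perp$, and the symbol $T(\lambda)=1-\int e^{-i\lambda y}S(y)\,dy$ equals $T_0\oplus T_\perp$. Here
\[
s_0(y)=\frac{4}{\sqrt3\,\pi}\log\frac{2\cosh y+1}{2\cosh y-1},
\]
and $T_0=1-\hat s_0$ is the function \eqref{T0}; see \cite{Sob} and \cite[Section 9]{ALX}.

\begin{lemma}\label{symb}
{\rm(a)} $\re\hat s_0(\lambda\pm2i)<0$ for all real $\lambda$.

{\rm(b)} In the strip $|\im\lambda|\le2$ the only zeros of $T_0$ are $\pm\lambda_0$, and the only poles are $\pm i$. All of them are simple, and $T_0'(\lambda_0)>0$.

{\rm(c)} There is $\sigma_0\in(1,2)$ such that $\int e^{\sigma y}\|S_\perp(y)\|\,dy<1$ for $|\sigma|\le\sigma_0$.
\end{lemma}

\begin{proof}
Part (a) follows from
\[
\re\hat s_0(\lambda\pm2i)=-\frac{4}{\sqrt3}\,\frac{\lambda\sinh(\pi\lambda/6)+2\sqrt3\cosh(\pi\lambda/6)}{(\lambda^2+4)\cosh(\pi\lambda/2)}.
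\]
Thus $\re T_0>1$ on the boundary of the strip, and $T_0\to1$ at infinity in it. By the argument principle, $T_0$ has as many zeros as poles there, namely two. Since $T_0$ is even and $T_0(0)<0$, (b) follows.

Subtracting a constant from the kernel \eqref{S} does not change $S_\perp(y)$. Hence
\[
\|S_\perp(y)\|\le\frac{2}{\sqrt3\,\pi}\int_{-1}^1\Bigl|\frac1{\cosh y+t/2}-\frac1{\cosh y}\Bigr|dt\le\frac{4}{3\sqrt3\,\pi\cosh^2y}.
\]
For $|\sigma|\le1$ the integral in (c) is therefore at most $4/(3\sqrt3)<1$. Continuity in $\sigma$ gives (c).
\end{proof}

\subsection{Ends and their phases}
For a Hilbert space $\cG$ put $\cH_\sigma=e^{-\sigma y}L^2(\R_+;L^2(\mathbb S^2))\oplus\cG$. Let $0<\gamma<1/2$.

\begin{definition}
An \emph{end} is a self-adjoint operator $A=(1-S_+)\oplus D-B$ in $\cH_0$, where $D$ is bounded and positive definite and $B$ is compact from $\cH_{-\gamma}$ to $\cH_\gamma$. It is \emph{regular} if its kernel in $\cH_0$ is trivial.
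\end{definition}

\begin{lemma}\label{end}
The kernel of an end in $\cH_0$ is finite-dimensional and lies in $\cH_\gamma$. If the end is regular and $0<\sigma\le\gamma$, then $A$ maps $\cH_{-\sigma}$ onto itself, and its kernel there is spanned by one vector
\[
\bu\in\sin(\lambda_0y+\theta)+\cH_\gamma .
\]
The \emph{phase} $\theta\in\R/\pi\Z$ and the remainder in $\cH_\gamma$ are locally Lipschitz functions of $B$.
\end{lemma}

\begin{proof}
On the complement of the constants, $1-S_+$ is invertible in the weighted spaces by Lemma \ref{symb}(c). On the constants we use Krein's theorem \cite{Kr}: a Wiener--Hopf operator with a nonvanishing symbol $1-\hat k$, $k\in L^1(\R)$, is Fredholm, and its index is the winding number of the symbol up to a fixed sign. So $A$ is Fredholm in $\cH_{\pm\sigma}$, and by Lemma \ref{symb}(b) the two indices differ by $2$. The two operators are mutually adjoint, and the kernel in $\cH_{-\sigma}$ contains the kernel in $\cH_\sigma$. Hence the index in $\cH_{-\sigma}$ is $1$.

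Let $(G,\eta)\in\cH_{-\sigma}$ be a null vector, and extend $G$ by zero to $y<0$. The function $G_1=G-S*G$ is $O(e^y)$ for $y<0$, and is a component of $B(G,\eta)$ for $y>0$. So $e^{\gamma|y|}G_1\in L^2$. Invert $\hat G=T^{-1}\hat G_1$ on the line $\im\lambda=-\sigma$ and shift the line to $\im\lambda=\gamma$. This gives
\[
(G,\eta)\in c\cos\lambda_0y+c'\sin\lambda_0y+\cH_\gamma,
\]
where $c$, $c'$ and the remainder are bounded linear functions of $e^{\gamma|y|}G_1$. The vector lies in $\cH_0$ exactly when $c=c'=0$.

For a regular end the kernel in $\cH_\sigma$ is trivial. So $A$ is surjective in $\cH_{-\sigma}$ and has a one-dimensional kernel. The kernel of a surjective operator depends on the operator in a locally Lipschitz way.
\end{proof}

Two ends $A_1,A_2$ can be joined. On $L^2((0,L);L^2(\mathbb S^2))\oplus\cG_1\oplus\cG_2$ let $\pi_1(G,\eta_1,\eta_2)=(G,\eta_1)$ and $\pi_2(G,\eta_1,\eta_2)=(G(L-\cdot),\eta_2)$, the functions being extended by zero. Let $S_L$ be the compression to $(0,L)$ of the convolution with $S$, and put
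\[
A_L=(1-S_L)\oplus D_1\oplus D_2-\pi_1^*B_1\pi_1-\pi_2^*B_2\pi_2 .
\]

\begin{proposition}\label{glue}
Let $A_1$ and $A_2(\vartheta)$ be regular ends, where $\vartheta$ ranges over a compact interval, $D_2$ is fixed and $B_2(\vartheta):\cH_{-\gamma}\to\cH_\gamma$ is norm continuous. Choose real phases $\theta_1$ and $\theta_2(\vartheta)$, the latter continuous, and put $\Omega=\lambda_0L+\theta_1+\theta_2(\vartheta)$. Then there are $k\in\Z$ and $C$ such that
\[
\lfloor\Omega/\pi-Ce^{-\gamma L/6}\rfloor\le n_-(A')-k\le\lfloor\Omega/\pi+Ce^{-\gamma L/6}\rfloor
\]
for all large $L$, all $\vartheta$, and all self-adjoint $A'$ with $\|A'-A_L\|<e^{-\gamma L/2}$.
\end{proposition}

\begin{proof}
Extended by the identity on $y>L$, the operator $A_L$ is a fixed positive definite operator plus a compact operator that is norm continuous in $(L,\vartheta)$. So its spectrum below some fixed positive number consists of finitely many eigenvalues, which move continuously. All bounds below are uniform in $\vartheta$ by compactness.

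\emph{Step 1. Fix $0<\sigma\le\gamma$. For large $L$, the operator $A_L$ has at most one eigenvalue, counted with multiplicity, in $[-e^{-\sigma L},e^{-\sigma L}]$. If it has one, then $|\sin\Omega|\le CL^{1/2}e^{-\sigma L/2}$.}

Let $\|w\|=1$ and $\|A_Lw\|\le e^{-\sigma L}$. The difference $A_i\pi_iw-\pi_iA_Lw$ is the sum of a bounded vector supported in $y>L$ and the contribution of the $B$ of the opposite end. Both are $O(e^{-\sigma L})$ in $\cH_{-\sigma}$. By Lemma \ref{end} there are bounded linear functionals $c_i=c_i(w)$ with
\[
\|\pi_iw-c_i\bu_i\|_{\cH_{-\sigma}}\le Ce^{-\sigma L}.
\]
So $\pi_iw-c_i\bu_i$ has unweighted norm $O(e^{-\sigma L/2})$ on $\cG_i$ and on $y<L/2+1$. Comparing the two approximations on $|y-L/2|<1$, we find that
\[
c_1\sin(\lambda_0y+\theta_1)-c_2\sin(\Omega-\lambda_0y-\theta_1)=O(e^{-\sigma L/2})
\]
there. Hence $c_1+c_2\cos\Omega$ and $c_2\sin\Omega$ are $O(e^{-\sigma L/2})$. Since $\|w\|=1$, it follows that $|c_2|\ge cL^{-1/2}$. Thus the functional $c_2$ is injective on the spectral subspace in question, and both claims follow.

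\emph{Step 2. An approximate null vector.} Put $\Delta_n=\exp(-\gamma\pi n/(6\lambda_0))$. The $n$th \emph{window} is the set of $(L,\vartheta)$ for which $\Delta=\Omega-\pi n$ satisfies $|\Delta|\le\Delta_n$. In it $\Delta_n\asymp e^{-\gamma L/6}$. Let $w$ equal $\bu_1$ on $\cG_1$ and on $y<L/2$, and let it equal $(-1)^{n+1}\bu_2(L-\cdot)$ on the rest. Then $\|w\|\asymp L^{1/2}$.

Let $\chi$ be the indicator function of $y>L/2$, and let
\[
G=\chi\cdot\bigl(\sin(\lambda_0y+\theta_1-\Delta)-\sin(\lambda_0y+\theta_1)\bigr).
\]
Up to terms that decay exponentially away from the two ends, $w$ is $\sin(\lambda_0y+\theta_1)+G$. Using $A_1\bu_1=0$ on the left half and $A_2\bu_2=0$ on the right half, we get
\[
A_Lw=G-s_0*G+O(e^{-\gamma L/2}),\qquad|G-s_0*G|\le C|\Delta|e^{-|y-L/2|}.
\]
The Fourier transform of $(1-s_0*)(\chi e^{i\lambda_0y})$ is $T_0(\lambda)e^{-i(\lambda-\lambda_0)L/2}/(i(\lambda-\lambda_0))$. It equals $-iT_0'(\lambda_0)$ at $\lambda_0$ and vanishes at $-\lambda_0$. Consequently
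\begin{equation}\label{quasi}
\|A_Lw\|\le C\Delta_n,\qquad\la w,A_Lw\ra=-\tfrac12T_0'(\lambda_0)\sin\Delta+O(\Delta_n^2).
\end{equation}

\emph{Step 3. Counting.} By \eqref{quasi}, throughout the window $A_L$ has an eigenvalue $\ell=O(\Delta_n)$. By Step 1 with $\sigma=\gamma/12$, it is simple and the rest of the spectrum is at distance at least $c\Delta_n^{1/2}$ from $0$. So the number $k_n$ of eigenvalues below $\ell$ is constant in the window. Let $w'$ be the projection of $w$ onto the eigenspace of $\ell$. Then
\[
\bigl|\la w,A_Lw\ra-\ell\|w'\|^2\bigr|\le C\Delta_n^{-1/2}\|A_Lw\|^2\le C\Delta_n^{3/2}.
\]
Hence $\ell>0$ for $\Delta=-\Delta_n$ and $\ell<0$ for $\Delta=\Delta_n$.

Between the windows, Step 1 with $\sigma=\gamma/2$ shows that $A_L$ has no spectrum in $[-e^{-\gamma L/2},e^{-\gamma L/2}]$. The region between the windows $n$ and $n+1$ is connected, so on it $n_-(A')=n_-(A_L)=k_n+1=k_{n+1}$. In the $n$th window $n_-(A')\in\{k_n,k_n+1\}$. The assertion follows with $k=k_n+1-n$, which does not depend on $n$ for large $n$.
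\end{proof}

\subsection{The universal end}
For $\vartheta\in[-\pi/2,\pi/4]$ let $M_\vartheta$ be the operator in $L^2(\R^3)$ with kernel \eqref{M}, where $(\kappa,\beta)=(\cos\vartheta,\sin\vartheta)$. Take $\cG_2=L^2(|p|<1)$ and $D_2=1$. On $|p|>1$ use the variables $y=\log|p|$ and $G=|p|^{3/2}g$.

\begin{lemma}\label{univ}
Each $A_2(\vartheta)=1-M_\vartheta$ is a regular end. The operator $B_2(\vartheta)=M_\vartheta-S_+$, acting from $\cH_{-\gamma}$ to $\cH_\gamma$, is continuous in $\vartheta$ and Lipschitz near $\vartheta=0$.
\end{lemma}

\begin{proof}
The kernel of $B_2$ is $O(|p|^{-1}|q|^{-1})$ for $|p|,|q|<1$, and $O(|p|^{-1}|q|^{-5/2})$ for $|p|<1<|q|$. For $|p|,|q|>1$ it is $O(e^{-\max(y,y')})$ in the logarithmic variables. So $B_2$ is Hilbert--Schmidt from $\cH_{-\gamma}$ to $\cH_\gamma$, and it is continuous by dominated convergence. Near $\vartheta=0$ the same bounds hold for $\partial_\vartheta B_2$.

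It remains to prove regularity. The operator $M_\vartheta$ commutes with $O(3)$. If $\vartheta>-\pi/2$, we rescale so that $\kappa=1$ and $\beta=\tan\vartheta\le1$.

\emph{Functions with zero spherical means.} Put $a=p^2+q^2+1$. The odd part of $(a+p\cdot q)^{-1}$ is $-\int_0^\infty e^{-sa}\sinh(s\,p\cdot q)\,ds$. This is a negative semidefinite kernel, so $M_\vartheta\le0$ on odd functions. On even functions with zero spherical means we may replace $(a+p\cdot q)^{-1}$ by its even part minus $1/a$. That kernel lies between $0$ and $\frac43(p\cdot q)^2a^{-3}$. Now
\[
p^2\int\frac{4(p\cdot q)^2}{3\pi^2a^3}\,\frac{dq}{q^2}=\frac{|p|^4}{9(1+p^2)^{3/2}}\le\frac8{27}\Bigl((\tfrac34p^2+1)^{1/2}-1\Bigr)\le\frac8{27}d_0(p).
\]
Schur's test gives $M_\vartheta\le8/27$ on these functions. By continuity both bounds also hold for $\vartheta=-\pi/2$.

\emph{Radial functions.} Let $g=M_\vartheta g\in L^2$ be radial, and put $\xi=d_0^{-1/2}g$. For $\vartheta>-\pi/2$ we use the substitution $|p|=\frac2{\sqrt3}\sinh x$, known from the zero-range theory \cite{MF,GME}. With $|q|=\frac2{\sqrt3}\sinh x'$,
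\[
p^2+q^2\pm|p||q|+1=\tfrac43\bigl(\cosh(x+x')\mp\tfrac12\bigr)\bigl(\cosh(x-x')\pm\tfrac12\bigr).
\]
Integrating over the angles, we find that the odd extension of $G=|p|\,\xi\cosh x$ satisfies
\begin{equation}\label{rad}
(1-w)G=s_0*G\ \text{ on }\R,\qquad\int(1-w)G^2dx<\infty,
\end{equation}
with $w=\tan\vartheta/\cosh x$. For $\vartheta=-\pi/2$, the substitution $|p|=\frac2{\sqrt3}e^x$, $G=p^2\xi$ gives \eqref{rad} with $w=-e^{-x}$.

If $\vartheta<\pi/4$, then $G\in L^2$. If $\vartheta=\pi/4$, the right side of \eqref{rad} is the smooth odd function $\int_0^\infty(s_0(x-x')-s_0(x+x'))G(x')\,dx'$. So $G$ has at most a simple pole at $0$, and we read it as a principal value. In every case $G\in H^{-1}(\R)$ and $T_0\hat G=\widehat{wG}$.

We have $e^{\sigma x}wG\in H^{-1}$ for $-1/2\le\sigma\le1$. For $w=-e^{-x}$ this uses $|wG|\le|s_0*G|$ and $e^{-x/2}G\in L^2$. So $\widehat{wG}$ is analytic near the real axis. It vanishes at $\pm\lambda_0$, because $\hat G\in L^2_{\rm loc}$. Lemma \ref{symb}(b) and the Paley--Wiener theorem give $e^{\sigma x}G\in H^{-1}$ for $0\le\sigma\le1$. Repeating the argument extends this to $\sigma=2$.

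Since $\hat s_0(\lambda+2i)$ decays exponentially, the function $e^{2x}(1-w)G$, whose Fourier transform is $(\hat s_0\hat G)(\lambda+2i)$, lies in $H^1$. Parseval's identity gives
\[
\int e^{4x}(1-w)G^2\,dx=\frac1{2\pi}\int\re\hat s_0(\lambda+2i)\,|\hat G(\lambda+2i)|^2\,d\lambda .
\]
The left side is nonnegative. By Lemma \ref{symb}(a), $G=0$.
\end{proof}

We define the function in Theorem \ref{main} by
\[
\Theta(\vartheta)=\theta_2(\vartheta)-\theta_2(0),
\]
where $\theta_2$ is a continuous choice of the phase of $1-M_\vartheta$.

\section{Zero modes of the operator $H(0)$}

In this section all objects are taken at the critical point. In particular $\rho=\min(|p|,1)$.

\begin{lemma}\label{zero}
The map $\Psi\mapsto(\Lambda^\circ)^{-1}JU\Psi$ is a bijection of $\Ker H(0)$ onto $\Ker\cA^\circ$. If $\Psi\in\Ker H(0)$ and $f=JU\Psi$, then
\[
E_0^{-\gamma}\Psi\in L^2,\qquad\rho^{-1/2}\la\psi,Jf(\cdot)\ra\in L^2(X^*).
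\]
\end{lemma}

\begin{proof}
If $H(0)\Psi=0$ and $f=JU\Psi$, then $U^*f=E_0\Psi$. So $f$ determines $\Psi$, and $\cB^\circ f=0$. Thus the map is injective and takes values in $\Ker\cA^\circ$.

Conversely, let $f$ be the image under $\Lambda^\circ$ of a null vector of $\cA^\circ$. By \eqref{d}, $f=\xi_1\psi+\eta$, where $\rho^{1/2}\xi_1\in L^2(\bB)$ and $\eta\in\cK$. Put $F=uf$. Testing against vectors that vanish near $p=0$ gives $b(p)f(p)=u\Gamma(p)$, where
\[
\Gamma(p,x)=\frac2{(2\pi)^3}\int\cos((q+p/2)\cdot x)\,\frac{\hat F(q,p+q/2)}{E_0(p,q)}\,dq .
\]
Multiplying by $uJ$, we get
\begin{equation}\label{Feq}
F(p)=vr_pF(p)+v\Gamma(p).
\end{equation}
Put $n(p)=\|F(p)\|_Y$ and $\ell(p)=\|v\Gamma(p)\|_Y$. We shall prove that
\[
(P_\sigma)\qquad\qquad\rho^{1/2-\sigma}n\in L^2(X^*)
\]
holds for some $\sigma>1$.

\emph{Step 1: $(P_0)$ holds.} Since $\la x\ra^{3/2+\nu}|v|\le C\la x\ra^{-1/2-\nu}$, \eqref{hardy} gives
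\begin{equation}\label{ell}
\ell(p)^2\le C\int\frac{\rho(q)^{1+2\nu}|\hat F(q,p+q/2)|^2}{E_0(p,q)^2}\,dq .
\end{equation}
Multiply by $\rho(p)$ and integrate in $p$ first. For the part $\xi_1F_0$ of $F$, use $\rho(p)\rho(q)^{2\nu}E_0^{-2}\le C\rho(p)^{2\nu-3}$ and $\varphi\in L^2\cap L^\infty$. For the part $u\eta$, use $\rho(p)\rho(q)E_0^{-2}\le C\rho(p)^{-2}$ and \eqref{hardy}. This shows that $\rho^{1/2}\ell\in L^2$. Finitely many applications of \eqref{gain} to \eqref{Feq} give $n(p)\le C(\|f(p)\|+\ell(p))$, and $(P_0)$ follows.

\emph{Step 2: a scalar equation.} Put $\xi(p)=\hat F(p,0)/\sqrt{4\pi}$. For small $p$ we have $|r_p-\omega^{-1}|\le C|p|^{\nu/2}\omega^{-1-\nu/4}$. So by \eqref{hardy} the compact operators $vr_p$ in $Y$ converge in norm to $v\omega^{-1}$ as $p\to0$. The kernel of $1-v\omega^{-1}$ in $Y$ is $\R F_0$, and $\hat F_0(0)\ne0$. Hence \eqref{Feq} implies
\begin{equation}\label{nxi}
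n(p)\le C(|\xi(p)|+\ell(p))\qquad\text{for small }p.
\end{equation}
Pair $b(p)f(p)=u\Gamma(p)$ with $\psi$, and use $b_0\psi=0$ and \eqref{pair}. For $p\in\bB$ we obtain
\begin{equation}\label{scalar}
\frac{\sqrt3}2|p|\,\xi(p)-\frac1{\pi^2}\int_{\bB}\frac{\xi(q)\,dq}{Q(p,q)}=\int\cD(p,q)\,dq+O(|p|^{1+\nu}n(p)),
\end{equation}
where
\[
\cD(p,q)=\frac{2\varphi(q+p/2)\hat F(q,p+q/2)}{(2\pi)^3E_0(p,q)}-\frac{1_{\bB}(q)\,\xi(q)}{\pi^2Q(p,q)}.
\]
The functions $\varphi$ and $\hat F(q,\cdot)$ are $\nu$-H\"older continuous, and $E_0-Q$ vanishes to fourth order at the origin. Therefore
\begin{align*}
|\cD(p,q)|&\le Cn(q)(|p|+|q|)^{\nu-2},\\
|\cD(p,q)-\cD(0,q)|&\le Cn(q)|p|^\nu|q|^{-2}\qquad(|q|\ge|p|).
\end{align*}

\emph{Step 3: if $0\le\sigma<1$ and $\sigma+\nu\ne1$, then $(P_\sigma)$ implies $(P_{\sigma'})$ for every $\sigma'<\min(\sigma+\nu,\sigma_0)$.} By \eqref{ell}, $\ell(p)\le C|p|^{\sigma+\nu-2}$ on $\bB$. By the bounds on $\cD$ and the Cauchy--Schwarz inequality,
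\[
\int\cD(p,q)\,dq=c_0+O(|p|^{\sigma+\nu-1}).
\]
Here $c_0=0$ if $\sigma+\nu<1$. If $\sigma+\nu>1$, then $c_0=\int\cD(0,q)\,dq$, and we split the integral at $|q|=|p|$.

Let $G=p^2\xi(p)$ for $|p|=\delta e^{-y}$, $y>0$, and let $G=0$ for $y<0$. Then $G\in L^2$ by $(P_0)$, and \eqref{scalar} becomes
\[
G-S*G=c_1e^{-y}1_{y>0}+G_1,\qquad e^{sy}G_1\in L^2\quad(-1/2\le s\le\sigma').
\]
The constant $c_1$ does not depend on the direction of $p$. Therefore
\[
\hat G(\lambda)=\frac{c_1}{(1+i\lambda)T_0(\lambda)}+T(\lambda)^{-1}\hat G_1(\lambda).
\]
The right side has no pole at $\lambda=i$, because $T_0$ has one there. It has no poles at $\pm\lambda_0$, because $\hat G\in L^2$. By Lemma \ref{symb} and the Paley--Wiener theorem, $e^{\sigma'y}G\in L^2$. This means that $|p|^{1/2-\sigma'}\xi\in L^2(\bB)$. Now \eqref{nxi} and the bound on $\ell$ give $(P_{\sigma'})$.

\emph{Step 4: conclusion.} Finitely many applications of Step 3 give $(P_{1+2\gamma})$ for small $\gamma$. Then $\xi_1F_0=F-u\eta$ is square integrable, so $f\in\cK$ and $\cB^\circ f=0$. Put $\Psi=E_0^{-1}U^*f$. By \eqref{E},
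\[
\|\Psi\|^2+\|E_0^{-\gamma}\Psi\|^2\le C\int\rho^{-1-4\gamma}n^2\,dp<\infty .
\]
The equation $\cB^\circ f=0$ reads $f=JU\Psi$, and hence $H(0)\Psi=0$. Finally, $\la\psi,Jf(p)\ra=\la\phi,F(p)\ra=O(n(p))$.
\end{proof}

\section{The number of eigenvalues of the operator $H_\mu(K)$}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to treat $z<\tau_\mu(K)$. The case $z=\tau_\mu(K)$ then follows, with a larger $C$, because $N_\mu(K,\cdot)$ is left continuous and $\Theta$ is continuous.

Write $A=\cA^\sharp$. By Proposition \ref{red} and \eqref{pos}, $A^\circ$ is an end in the variable $y=\log(\delta/|p|)$. Dropping the $\cK_-$ component identifies $\Ker\cA^\circ$ with $\cN=\Ker A^\circ$. So Lemmas \ref{end} and \ref{zero} give $n_0=\dim\cN<\infty$. Let $P$ be the orthogonal projection onto $\cN$. Since $\cN\subset\cH_\gamma$, the operator $A_1=A^\circ+P$ is a regular end.

Put $L=\log(\delta/R)$. The dilation $p\mapsto p/R$ turns $M$ into the compression of $M_\vartheta$ to $|p|<e^L$. Cutting off $B-P$ to $y<L$ changes it by $O(R^\gamma)$. Hence, by Proposition \ref{red},
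\[
A+P=A_L+O(R^\gamma),
\]
where $A_L$ joins $A_1$ and the end $A_2(\vartheta)$ of Lemma \ref{univ}. Let $k$ be the integer of Proposition \ref{glue}, and define $\kappa_*$ by
\[
\lambda_0\log(\kappa_*/\delta)=\theta_1+\theta_2(0)+\pi k .
\]
Then $\Phi=\Omega/\pi+k$. For small $R$ and every self-adjoint $A'=A+P+O(R^\gamma)$ we get
\begin{equation}\label{final}
\lfloor\Phi-CR^{\gamma/6}\rfloor\le n_-(A')\le\lfloor\Phi+CR^{\gamma/6}\rfloor .
\end{equation}
Since $n_-(A+P)\le n_-(A)\le n_-(A+P)+n_0$, the bounds \eqref{law} follow from \eqref{count}, with $\gamma/6$ renamed $\gamma$ at the end of the proof.

It remains to remove $n_0$ when $K=0$ and $\mu\le1$. Then $\beta\le0$ and $\mu^{-1}-1\asymp|\beta|$. Let $\Psi\in\Ker H(0)$ and $f=JU\Psi$. Since $U^*f=E_0\Psi$,
\begin{align*}
\cB f&=(\mu^{-1}-1)Jf+\kappa^2U(E_0+\kappa^2)^{-1}\Psi,\\
\la f,\cB f\ra&=(\mu^{-1}-1)\la\Psi,E_0\Psi\ra+\kappa^2\la\Psi,E_0(E_0+\kappa^2)^{-1}\Psi\ra\ge c(|\beta|+\kappa^2)\|\Psi\|^2 .
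\end{align*}
Here and below the constants are uniform in $\Psi$, because $n_0<\infty$.

By Lemma \ref{weight}, $\Lambda(g,\eta)=d^{-1/2}g\psi+\tilde\eta$, with $d\ge c\rho$ and $\|\tilde\eta\|\le C\|(g,\eta)\|$. So Lemma \ref{zero} gives $\|\Lambda^*Jf\|\le C\|\Psi\|$. Moreover
\[
\|(E_0+\kappa^2)^{\gamma-1}U^*\Lambda\|\le C\kappa^{2\gamma-1}.
\]
For the term $\tilde\eta$ this holds because $E_0^{-1/2}U^*$ is bounded. For the other term it follows from $\rho^{-1/2}\|(\omega+\rho^2)^{\gamma-1}\varphi\|_2\le C\rho^{2\gamma-1}$. Since $E_0^{-\gamma}\Psi\in L^2$, we conclude that $\|\Lambda^*\cB f\|\le C(|\beta|+\kappa^{1+2\gamma})\|\Psi\|$.

Let $w$ be $\Lambda^{-1}f$ with its $\cK_-$ component dropped. These vectors form a space $\cN'$, which tends to $\cN$ as $R\to0$. So $\cN'$ is a complement of $\cN^\perp$ for small $R$. By \eqref{max}, $\la w,Aw\ra\ge\la f,\cB f\ra$. By the definition of the Schur complement, $\|Aw\|\le C\|\Lambda^*\cB f\|$. Thus $\|Aw\|^2\le CR^{4\gamma}\la w,Aw\ra$ on $\cN'$. For $w\in\cN'$ and $w'\in\cN^\perp$ it follows that
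\[
\la w+w',A(w+w')\ra\ge\la w',(A+P-CR^{4\gamma})w'\ra .
\]
Hence $n_-(A)\le n_-(A+P-CR^{4\gamma})$, and \eqref{final} gives the upper bound without $n_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{geom} and \ref{thK}]
For $K=0$ and $\mu=1$ we have $R=|z|^{1/2}$ and $\vartheta=0$. For $K=0$, $\mu<1$ and $z=0$ we have $R=(1-\mu)\la\phi,v\phi\ra$ and $\vartheta=-\pi/2$. In both cases \eqref{law} holds without $n_0$. The counting function is monotone in $R$; in the second case this is because $\mu^{-1}H_\mu(0)$ decreases with $\mu$. So it reaches the value $n$ at a point where $\Phi=n+O(R^\gamma)$. Solving for $R$ gives Theorem \ref{geom}.

Let $\mu=1$ and $K\ne0$. Then $E_{\min}(K)=K^2/6+O(|K|^4)$, and Theorem \ref{thr} gives $\beta=\frac1{18}\sum a_jK_j^2\,(1+O(|K|^{2\nu}))$. In particular $\tau(K)>0$. For $z=0$ we have $R=6^{-1/2}|K|(1+O(K^2))$ and $\vartheta=O(|K|)$. For $z=\tau(K)$ we have $R=\sqrt2\,\beta$ and $\vartheta=\pi/4$. Substituting these values into \eqref{law} gives Theorem \ref{thK}.
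\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
For a unit vector $\Psi_0$, let $\mathcal F$ be the set of $v\in\mathcal R$ for which some $\Psi\in\Ker H(0)$ satisfies $\|\Psi-\Psi_0\|\le1/2$. By weak compactness $\mathcal F$ is closed. The set $\{n_0>0\}$ is a countable union of such sets. By Baire's theorem it suffices to show that $\mathcal F$ has no interior point.

Suppose that $v$ is an interior point. Let $\chi_1,\chi_2$ be indicator functions of balls in $X$ centred at $0$; on three-particle states they act in the variable $x_2-x_3$. Choose $\chi_1$ so that $\|\chi_1\Psi_0\|\ge3/4$. Since $\phi\notin L^2$, we can choose $\chi_2$ so that $\|\chi_1\phi\|^2<\frac1{36}\|\chi_2\phi\|^2$. The eigenvalue in Hypothesis \ref{hyp} is simple. So the implicit function theorem gives a smooth curve
\[
v_s=v+s\chi_1-t(s)\chi_2\in\mathcal R,\qquad t(0)=0,\qquad t'(0)=\|\chi_1\phi\|^2/\|\chi_2\phi\|^2 .
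\]
For all small $s$ we have $0<t'(s)<1/36$, and there is a zero mode $\Psi_s$ with $\|\Psi_s-\Psi_0\|\le1/2$.

The uncountable set $\{(s,\Psi_s)\}$ lies in a separable metric space, so it contains one of its accumulation points $(s,\Psi_s)$. Divide the identity $\la\Psi_s,(v_{s'}-v_s)\Psi_{s'}\ra=0$ by $s'-s$ and pass to the limit along a sequence converging to this point. We get
\[
\tfrac1{16}\le\|\chi_1\Psi_s\|^2=t'(s)\|\chi_2\Psi_s\|^2<\tfrac1{36}\cdot\tfrac94=\tfrac1{16},
\]
a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} Zh.~I. Abdullaev and S.~N. Lakaev, Asymptotics of the discrete spectrum of the three-particle Schr\"odinger difference operator on a lattice, Theoret. and Math. Phys. 136 (2003), 1096--1109.

\bibitem{AHW} S. Albeverio, R. H{\o}egh-Krohn and T.~T. Wu, A class of exactly solvable three-body quantum mechanical problems and the universal low energy behavior, Phys. Lett. A 83 (1981), 105--109.

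\bibitem{ALM} S. Albeverio, S.~N. Lakaev and Z.~I. Muminov, Schr\"odinger operators on lattices. The Efimov effect and discrete spectrum asymptotics, Ann. Henri Poincar\'e 5 (2004), 743--772.

\bibitem{ALX} S. Albeverio, S.~N. Lakaev and A.~M. Xalxo'jaev, Discrete spectrum asymptotics for the three-particle Hamiltonians on lattices, arXiv:math/0703301.

\bibitem{BFT} G. Basti, D. Ferretti and A. Teta, A zero-range model for the Efimov effect in the Born--Oppenheimer approximation, arXiv:2601.20762.

\bibitem{BH} E. Braaten and H.-W. Hammer, Universality in few-body systems with large scattering length, Phys. Rep. 428 (2006), 259--390.

\bibitem{DIK} P. Deift, A. Its and I. Krasovsky, Eigenvalues of Toeplitz matrices in the bulk of the spectrum, Bull. Inst. Math. Acad. Sin. (N.S.) 7 (2012), 437--461.

\bibitem{Efi} V. Efimov, Energy levels arising from resonant two-body forces in a three-body system, Phys. Lett. B 33 (1970), 563--564.

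\bibitem{FFT} D. Fermi, D. Ferretti and A. Teta, Rigorous derivation of the Efimov effect in a simple model, arXiv:2306.12157.

\bibitem{GME} A.~O. Gogolin, C. Mora and R. Egger, Analytical solution of the bosonic three-body problem, Phys. Rev. Lett. 100 (2008), 140404.

\bibitem{Kr} M.~G. Krein, Integral equations on a half-line with kernel depending upon the difference of the arguments, Uspekhi Mat. Nauk 13 (1958), no.~5, 3--120.

\bibitem{L93} S.~N. Lakaev, The Efimov effect in a system of three identical quantum particles, Funct. Anal. Appl. 27 (1993), 166--175.

\bibitem{L26} S.~N. Lakaev, Efimov effect in an internal spectral gap of a three-particle lattice Hamiltonian, arXiv:2610.26284.

\bibitem{MF} R.~A. Minlos and L.~D. Faddeev, Comment on the problem of three particles with point interactions, Soviet Phys. JETP 14 (1962), 1315--1316.

\bibitem{Sob} A.~V. Sobolev, The Efimov effect. Discrete spectrum asymptotics, Comm. Math. Phys. 156 (1993), 101--126.

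\bibitem{Tam} H. Tamura, The Efimov effect of three-body Schr\"odinger operators: asymptotics for the number of negative eigenvalues, Nagoya Math. J. 130 (1993), 55--83.

\bibitem{Yaf} D.~R. Yafaev, On the theory of the discrete spectrum of the three-particle Schr\"odinger operator, Math. USSR-Sb. 23 (1974), 535--559.

\end{thebibliography}

\end{document}
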